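\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\eps}{\epsilon}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HFl}{\mathrm{HF}^{\mathrm{loc}}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\wt}{\mathrm{wt}}
\DeclareMathOperator{\Tr}{Tr}

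\begin{document}

\title[Hofer--Zehnder conjecture and big quantum cohomology]{The Hofer--Zehnder conjecture for generically semisimple quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the homological Hofer--Zehnder conjecture in characteristic zero for closed semipositive symplectic manifolds, and for K\"ahler manifolds with nef anticanonical class, whose big quantum cohomology is generically semisimple. This covers all coadjoint orbits of compact Lie groups and all rational symplectic four-manifolds. We also show that an excess of fixed points forces at least $cp$ simple periodic orbits, counted homologically, of each large prime period $p$, where earlier arguments guarantee one. The main tool is a bulk-deformed Floer complex in characteristic $p$, which is defined below an energy proportional to $p$ and carries a strict action of $\Z/p$.
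\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Introduction and main results}
An orientation- and area-preserving diffeomorphism of the two-sphere has either two periodic points or infinitely many. This theorem of Franks \cite{Fr} descends from the Poincar\'e--Birkhoff theorem, and irrational rotations realize its first alternative. In higher dimensions the number two is replaced by the total Betti number, the lower bound for fixed points in the homological Arnold conjecture. Hofer and Zehnder \cite[p.~263]{HZ} suggested that any excess over the Arnold bound should force infinitely many periodic points. Shelukhin \cite{Sh} made this precise using local Floer homology. Write $\Fix(\phi)$ for the set of contractible fixed points of a Hamiltonian diffeomorphism $\phi$. When it is finite and $\K$ is a field, put
\[
N(\phi,\K)=\sum_{x\in\Fix(\phi)}\dim_\K\HFl(\phi,x;\K).
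\]

\begin{conj}\label{conj}
If $(M,\omega)$ is closed and $N(\phi,\K)>\dim H_*(M;\K)$, then $\phi$ has infinitely many periodic points.
\end{conj}

Shelukhin proved this for monotone manifolds with semisimple small quantum cohomology; see \cite{Al,CGG} for other approaches. Atallah and Lou \cite{AL} replaced monotonicity by semipositivity. Bai and Xu \cite{BX} treated all toric manifolds, using deformations by divisor classes to achieve semisimplicity. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} observe that the argument extends to any closed manifold whose small quantum cohomology, defined by integer-valued virtual counts, is semisimple.

These results leave out basic examples. The isotropic Grassmannian $IG(2,6)$ carries Hamiltonian diffeomorphisms with finitely many periodic points, but its small quantum cohomology is not semisimple, and no divisor class makes it so. Its \emph{big} quantum cohomology is generically semisimple \cite{MPS}. We show that this weaker property suffices, and we obtain many more orbits.

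Call $(M,\omega)$ \emph{nef} if some compatible almost complex structure has no holomorphic sphere of negative Chern number. Semipositive manifolds are nef, and so are Fano manifolds with any K\"ahler form. Let $r_p(\phi)$ be the number of simple contractible $p$-periodic \emph{orbits}, each counted with the dimension of its local Floer homology over $\F_p$.

\begin{thm}\label{main}
Let $(M,\omega)$ be a closed nef symplectic manifold with generically semisimple big quantum cohomology. Let $\phi$ be a Hamiltonian diffeomorphism with finitely many contractible fixed points and
\[
N(\phi,\Q)>\dim H_*(M;\Q).
\]
Then there is $c>0$ such that the following hold for every sufficiently large prime $p$.
\begin{enumerate}
\item[(i)] The map $\phi$ has a simple contractible $p$-periodic point.
\item[(ii)] If it has only finitely many such points, then $r_p(\phi)\geq cp$.
\end{enumerate}
\end{thm}

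\begin{cor}\label{cor}
The conclusions of Theorem \ref{main}, and hence Conjecture \ref{conj} in characteristic zero, hold for
\begin{enumerate}
\item[(a)] every coadjoint orbit of a compact connected Lie group, with its Kirillov--Kostant--Souriau form;
\item[(b)] every symplectic blow-up of $\C P^2$ or $S^2\times S^2$ at finitely many points, of any sizes.
\end{enumerate}
\end{cor}

\begin{proof}
The manifolds in (a) are the flag varieties $G/P$. They are Fano, and their generic semisimplicity is a theorem of Li, Liu, Yu and Zhang \cite{LLYZ}. Those in (b) are semipositive and deformation equivalent to rational surfaces, for which generic semisimplicity is due to Bayer \cite{Ba}.
\end{proof}

\begin{remark}
The arguments of \cite{Sh,AL,BX} give a number of $p$-periodic \emph{points} that is linear in $p$, which a bounded number of orbits can supply. Part (ii) gives $cp^2$ points. To our knowledge this is new even for $\C P^n$, $n\geq2$. If all iterates of $\phi$ are non-degenerate, the number of periodic points of period at most $k$ is therefore at least a constant times $k^3/\log k$, instead of $k^2/\log k$. The order in (ii) matches that of integrable twist maps of the sphere, whose points of prime period $p$ fill $O(p)$ circles.
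\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. Generic semisimplicity is essential to our argument, and the nef condition lets us use classical transversality. In particular, we do not recover the results of \cite{BX,BSWX} for manifolds that are not nef. For non-degenerate $\phi$ the theorem implies the conjecture over every field, since $N(\phi,\K)$ is then independent of $\K$ and $\dim H_*(M;\K)\geq\dim H_*(M;\Q)$. For degenerate $\phi$ in positive characteristic we add nothing to \cite{Sh,AL}.
\end{remark}

Conjecture \ref{conj} is automatic where the Conley conjecture holds, that is, where every Hamiltonian diffeomorphism has infinitely many periodic points; see \cite{GG2}. Coadjoint orbits are not of this kind, since a generic element of a maximal torus has finitely many periodic points. Other criteria for infinitely many periodic points on arbitrary closed manifolds, involving non-contractible orbits or symplectically degenerate maxima, are proved in \cite{BSWX}.

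\subsection{Setup}
Throughout, $M$ is connected, $B=\dim H^*(M;\Q)$, and $J_0$ is a compatible almost complex structure without spheres of negative Chern number. On a semipositive manifold a generic $J_0$ has this property. Let $\Lambda_\K$ be the universal Novikov field of sums $\sum a_iT^{\lambda_i}$ with $a_i\in\K$ and $\lambda_i\to+\infty$. Let $\nu$ be its valuation and $\Lambda^0_\K=\{\nu\geq0\}$.

Choose a homogeneous basis $\{e_\alpha\}$ of $H^{ev}(M;\Z)$ modulo torsion, containing $1$. Let $\{e^\alpha\}$ be its dual for the Poincar\'e pairing $\langle\cdot,\cdot\rangle$. For formal variables $\mathbf t=(t_\alpha)$ and $\bb=\sum t_\alpha e_\alpha$, the big quantum product is defined by
\begin{equation}\label{eq:big}
\langle a*a',a''\rangle=\sum_{A}\sum_{m\geq0}\frac{T^{\omega(A)}}{m!}\,\GW_{0,m+3,A}(a,a',a'',\bb,\dots,\bb).
\end{equation}
Let $\mathsf M_a$ denote multiplication by $a$ on the even part.

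\begin{definition}
The big quantum cohomology is \emph{generically semisimple} if the discriminant
\[
\cD(\mathbf t)=\det\big(\Tr(\mathsf M_{e_\alpha}\mathsf M_{e_\beta})\big)\in\Lambda^0_\Q[[\mathbf t]]
\]
is not zero.
\end{definition}

The hypothesis of \cite{Sh,AL} in characteristic zero is the stronger condition $\cD(0)\neq0$. By the divisor axiom, a class $A$ enters $\cD$ through the exponential of a linear form in the degree two variables. These exponentials are linearly independent. So the definition agrees with the usual one with independent Novikov variables, and it depends only on the deformation class of $\omega$.

\subsection{Overview}
We follow Shelukhin's strategy: semisimplicity bounds the bars of a Floer complex, while $\Z/p$-symmetry makes them long. To use generic semisimplicity one must deform Floer theory by a class $\bb$ of higher degree, as Usher \cite{Us} and Fukaya--Oh--Ohta--Ono \cite{FOOO} do in characteristic zero. The factors $1/m!$ prevent this in characteristic $p$. However, if $\bb$ is multiplied by $T^\kappa$, the offending terms have energy proportional to $p$ or larger. We therefore work modulo $T^E$, with $E$ a small multiple of $p$.

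Section \ref{sec:upper} bounds the bars of this truncated complex by a constant independent of $p$. A long bar would give an odd class, and from it we produce a square-zero element of quantum cohomology. This is a Floer-theoretic version of the argument of Hertling, Manin and Teleman \cite{HMT} that semisimplicity excludes odd cohomology.

Section \ref{sec:equiv} shows that below energy $E$ one can achieve transversality while keeping the $\Z/p$-symmetry. If there are no new $p$-periodic points, the non-local trajectories then cancel in groups of $p$. This proves (i).

For (ii) we use the equivariant pair-of-pants product of Seidel \cite{Se2} and Shelukhin--Zhao \cite{SZ} to compare the Tate complex with the cone of $1-\tau$, where $\tau$ generates $\Z/p$. This cone already appears in \cite{Sh}. The gain comes from counting its bars: a simple non-degenerate orbit contributes $p$ generators to the Floer complex but only two to a minimal model of the cone.

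\section{Preliminaries}

\subsection{Truncated complexes}
The valuation of a matrix over $\Lambda_\K$ is the least valuation of its entries. By Smith normal form, a matrix $A$ has \emph{elementary divisors} $\lambda_1(A)\leq\lambda_2(A)\leq\cdots$ in $\R\cup\{\infty\}$, such that $\lambda_1+\dots+\lambda_j$ is the least valuation of a $j\times j$ minor. They satisfy
\begin{equation}\label{eq:PAQ}
\lambda_j(PAQ)\geq\lambda_j(A)+\nu(P)+\nu(Q).
\end{equation}
In particular, they do not decrease on passing to a submatrix. If $\nu(A)\geq0$, then $\min\{\lambda_j(A),E\}$ depends only on $A$ modulo $T^E$.

A \emph{complex modulo $T^E$} is a free $\Z/2$-graded $\Lambda^0_\K$-module of finite rank with an odd endomorphism $d$ such that $d^2\equiv0$ modulo $T^E$. A \emph{bar of length $\beta$} is a complex with basis $y,z$, where $dy=T^\beta z$ and $dz=0$.

\begin{lem}\label{lem:bars}
Let $\ell\leq E/2$. Reduced modulo $T^\ell$, a complex modulo $T^E$ is a direct sum of bars of length less than $\ell$ and a complex with zero differential. The lengths are the elementary divisors of $d$ that are less than $\ell$.
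\end{lem}

\begin{proof}
Suppose $\beta=\nu(d)<\ell$. After a homogeneous change of basis there are basis vectors $y,z$ with $dy=T^\beta z$, such that $z$ occurs in the differential of no other basis vector. Since $d^2\equiv0$, both $dz$ and the coefficient of $y$ in the differential of any basis vector are divisible by $T^{E-\beta}$, hence by $T^\ell$. The block of $d$ on the remaining basis vectors still squares to zero modulo $T^E$. Now induct on the rank.
\end{proof}

\subsection{Floer trajectories}
All Hamiltonians are $1$-periodic in time, and all almost complex structures are compatible and independent of the domain. Let $\Sigma_k=\R\times\R/k\Z$. A \emph{$k$-orbit} of a Hamiltonian $F$ is a contractible solution $\R/k\Z\to M$ of Hamilton's equation. A \emph{$k$-trajectory} is a solution $u:\Sigma_k\to M$ of
\[
\partial_su+J(\partial_tu-X_F(t,u))=0
\]
asymptotic to $k$-orbits. A non-degenerate $k$-orbit $x$ is \emph{even} or \emph{odd} according as $\det(1-d\phi_F^k)$ is positive or negative at $x(0)$. The signed number of $k$-orbits is $\chi(M)$, by homotopy invariance of the index of a Nielsen class.

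\begin{definition}
The pair $(F,J)$ is \emph{$(k,E)$-regular} if the following hold for spheres and trajectories of energy at most $E$.
\begin{enumerate}
\item[(R1)] Simple $J$-spheres and simple stable maps are regular in the sense of \cite[Chapter 6]{MS}, and all $J$-spheres have $c_1\geq0$.
\item[(R2)] The $k$-orbits are non-degenerate and miss all spheres with $c_1\leq1$.
\item[(R3)] The $k$-trajectories have surjective linearization, and those of index at most $2$ miss all spheres with $c_1=0$.
\end{enumerate}
\end{definition}

These are the conditions of Hofer and Salamon \cite{HS}. By Gromov compactness, (R1) holds for generic $J$ close to $J_0$, where the required closeness depends on $E$. We use the standard gluing theorems and coherent orientations of \cite{HS,MS,PSS}.

\subsection{Local Floer homology}\label{sec:local}
Let $H$ generate $\phi$, and suppose that $\Fix(\phi^k)$ is finite. If $F$ is close to $H$, each $k$-orbit $y$ of $F$ lies near a unique $k$-orbit of $H$. Let $\eta(y)$ be the difference of their actions, measured along the short cylinder between them. A $k$-trajectory is \emph{local} if all its loops stay near one $k$-orbit $x$ of $H$. Its energy is then a difference of two values of $\eta$. The local trajectories near $x$ define an integral complex that computes $\HFl(\phi^k,x)$. In particular $N(\phi,\F_p)\geq N(\phi,\Q)$.

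We use the following standard crossing energy estimate; see \cite{GG1,Sh,AL}.
\begin{enumerate}
\item[(L1)] There is $\eps_k>0$ such that, for $(F,J)$ near $(H,J_0)$, every $k$-trajectory of energy less than $\eps_k$ is local. As $F\to H$, we have $\eta\to0$, and local trajectories converge uniformly, with derivatives, to the constant trajectories at the orbits of $H$.
\end{enumerate}
Indeed, small energy makes $\partial_su$ uniformly small, so each loop of $u$ is close to one of finitely many orbits.

Call an odd prime $p$ \emph{admissible} if no $d\phi_x$ with $x\in\Fix(\phi)$ has a primitive $p$-th root of unity as an eigenvalue, and no loop of length at most $\|X_H\|_{C^0}+1$ has order $p$ in $\pi_1(M)$. If $\Fix(\phi)$ is finite, all large primes are admissible. The second condition ensures that a $1$-periodic $p$-orbit is the iterate of a $1$-orbit. For admissible $p$ and $x\in\Fix(\phi)$ we have:
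\begin{enumerate}
\item[(L2)] $\dim\HFl(\phi^p,x;\F_p)=\dim\HFl(\phi,x;\F_p)$, by \cite[Theorem 1.1]{GG1}.
\item[(L3)] If $F$ is close to $H$, every $p$-orbit of $F$ near $x$ is $1$-periodic.
\end{enumerate}
The last fact is the argument of Shub and Sullivan \cite{SS}. In a chart, with $\psi=\phi_F$,
\[
\psi^p(y)-y=\Big(\sum_{i<p}(d\phi_x)^i+o(1)\Big)(\psi(y)-y),
\]
and the sum is invertible.

\section{Semisimplicity modulo a prime}\label{sec:semi}
From now on $M$ is as in Theorem \ref{main}.

\begin{lem}
There are an integral class $\bb\in\bigoplus_{j\geq1}H^{2j}(M;\Z)$ and a number $\kappa>0$ with $\cD(T^\kappa\bb)\neq0$.
\end{lem}

\begin{proof}
The product does not depend on the degree zero variable. Let $\cD_m$ be the lowest non-zero homogeneous part of $\cD$ in $\mathbf t$. Choose an integral point $\bb$ with $\cD_m(\bb)\neq0$, and take $\kappa>\nu(\cD_m(\bb))$. Then $\cD(T^\kappa\bb)\equiv T^{m\kappa}\cD_m(\bb)\not\equiv0$ modulo $T^{(m+1)\kappa}$.
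\end{proof}

Fix $\bb$ and $\kappa$, and let $*$ be the product at $T^\kappa\bb$. Write $c_0T^{C_0}$ for the leading term of its discriminant, and put
\[
C=2C_0+4.
\]

\begin{lem}[\cite{HMT}]\label{lem:odd}
We have $H^{odd}(M;\Q)=0$. Hence $\chi(M)=B$.
\end{lem}

\begin{proof}
If $a,a'$ are odd and $\langle a,a'\rangle\neq0$, then $a*a'$ is a non-zero even element of square zero. A semisimple commutative algebra has no such element.
\end{proof}

Call an odd prime $p$ \emph{good} if $c_0$ is a $p$-adic unit and $H_*(M;\Z)$ has no $p$-torsion. All large primes are good. For such $p$, the diagonal of $M\times M$ is dual to $\sum e_\alpha\otimes e^\alpha$ up to torsion of order prime to $p$.

\begin{prop}\label{prop:reduce}
Let $p$ be good and $C_0<E\leq p\kappa$. Discarding the terms of valuation at least $E$ in the structure constants of $*$, and reducing modulo $p$, gives a commutative product on $\bigoplus_\alpha\Lambda^0_{\F_p}e_\alpha$. It is associative modulo $T^E$, the form $\langle a*a',a''\rangle$ is symmetric, and the discriminant has valuation $C_0$.
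\end{prop}

\begin{proof}
Take $J$ satisfying (R1). For $\omega(A)\leq E$ and integral classes, the invariant in \eqref{eq:big} is the signed number of solutions of a generically perturbed Cauchy--Riemann equation on a sphere with three fixed and $m$ freely moving constrained points \cite{RT}, \cite[Chapter 7]{MS}. Only (R1) is needed to exclude bubbling here; see the proof of Lemma \ref{lem:compact}. The moduli space is finite and regular, so this count is also the virtual count. Thus the invariants are integers.

A term of valuation less than $p\kappa$ has $m<p$, so its coefficient is $p$-integral. The identities satisfied by $*$, and the leading term of the discriminant, therefore survive the reduction.
\end{proof}

\section{Upper bound on the bar-lengths}\label{sec:upper}
In this section we fix a good prime $p$, a number $E$ with $2C\leq E\leq p\kappa/4$, and a $(k,E+1)$-regular pair $(F,J)$. We construct a complex $(\CF_k,d)$ modulo $T^E$ over $\F_p$, generated by the $k$-orbits of $F$, and prove the following.

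\begin{thm}\label{thm:upper}
Let $n_k$ be the rank of $\CF_k$. Then $d$ has exactly $(n_k-B)/2$ elementary divisors less than $C$.
\end{thm}

\subsection{Solutions with marked points}\label{sec:marked}
Represent the classes $e_\alpha$, $e^\alpha$ and the homogeneous parts of $\bb$ by pseudocycles. A \emph{domain} is a possibly nodal Riemann surface with cylindrical ends and a flat Hamiltonian $1$-form $K_0$. In our examples $K_0$ is the pull-back of $F_t\,dt$ by a holomorphic map to a cylinder. A domain may carry some \emph{fixed} marked points, each labelled by a pseudocycle. We add $m<p$ ordered \emph{free} marked points, which range over the domain and may coincide. Each is labelled by a homogeneous part of $\bb$, and we sum over these labels.

For a family of domains, \emph{data} consist of
\begin{itemize}
\item a compactly supported perturbation $K$ of $K_0$, and
\item a diffeomorphism $\psi_j$ of $M$ near the identity for each marked point $z_j$,
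\end{itemize}
depending smoothly on the domain and on the free points. A \emph{solution} consists of a domain, free points, and a map $u$ asymptotic to orbits of $F$, with
\[
(du-X_K)^{0,1}=0,\qquad u(z_j)\in\psi_j(Z_j),
\]
where $Z_j$ is the label of $z_j$. Moving the cycles with the marked points is a device from \cite{Us}.

On the cylinder without fixed points we take translation invariant data and divide by translations. If moreover $m=0$, we use no perturbation and omit the constant solutions. Data are required to be \emph{consistent}: when the domain breaks, or a group of free points escapes along an end, they converge to the data of the pieces, with the induced orderings. Such data are constructed by induction on $m$, as in \cite[Section 9]{Se1}.

Let $e(u)$ be the topological energy of $u$, that is, the difference of actions between its ends. It differs from the geometric energy by the integral of the curvature of $K$. Define the \emph{weight}
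\[
\wt(u)=e(u)+m\kappa,
\]
which is additive under breaking. We keep the total curvature below $m\kappa/2$ on cylinders with $m\geq1$ free points and no fixed points. On all other domains we keep it below $m\kappa/2+1$. Thus
\[
\wt(u)\geq m\kappa/2\quad\text{and}\quad\wt(u)\geq m\kappa/2-1
\]
in these two cases. We count only rigid solutions of weight less than $E$, each with coefficient $\pm T^{\wt(u)}/m!$. Their geometric energy is at most $E+1$. Since $E\leq p\kappa/4$, configurations with $p$ or more free points in total are invisible modulo $T^E$.

\begin{lem}\label{lem:compact}
For generic consistent data, the spaces of solutions of weight less than $E$ and expected dimension at most one are oriented manifolds. Those of dimension zero are finite. Those of dimension one are compactified by once-broken solutions and by solutions over the boundary of the family.
\end{lem}

\begin{proof}
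A Gromov--Floer limit consists of pieces, each a solution on a domain with trees of spheres attached. It suffices to show that each piece has non-negative expected dimension, and expected dimension at least two if it has a non-constant bubble.

First take a cylinder with no marked points, on it or on its bubbles. Let $i$ be its index and $c\geq0$ the total Chern number of the bubbles. The expected dimension is $i+2c-1$. If the cylinder is non-constant then $i\geq1$, and (R3) gives $c\geq1$ or $i\geq3$ when there is a bubble. If it is constant, there is a bubble and (R2) gives $c\geq2$. The claim follows in each case.

On any other piece we may vary $K$ freely on an open set. So the universal space of principal components is regular, and evaluation at any finite set of distinct points is a submersion. Replace each tree separately by an underlying simple stable map with the same image \cite[Section 6.1]{MS}. By (R1) this does not increase the Chern number. Varying $K$ makes the attaching conditions transverse. Varying the $\psi_j$ independently makes all incidence conditions transverse, even when marked points coincide or lie on the same tree. The usual count then shows that the reduced configurations have dimension at least two less than the expected dimension of the piece. Limit sets of pseudocycles, and free points at a node, also occur only in codimension two.
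\end{proof}

\subsection{The deformed complex and its operations}
Counting solutions on $\Sigma_k$ without fixed points defines $d$. There are $\binom{m}{i}$ ways to distribute $m$ ordered points over two pieces with $i$ points on the first. Hence the factors $1/m!$ are compatible with breaking, and $d^2\equiv0$ modulo $T^E$. All terms of $d$ have positive weight.

Counting solutions on $\Sigma_k$ with one fixed point $(0,0)$, labelled by $e_\alpha$, defines an even map $\mu(e_\alpha)$ of valuation at least $-1$. Extend $\mu$ linearly and put
\[
\Delta=\sum_\alpha\mu(e_\alpha)\otimes\mu(e^\alpha).
\]
Let $\sigma$ exchange the two factors of $\CF_k\otimes\CF_k$, with the Koszul sign.

\begin{prop}\label{prop:relations}
Modulo $T^{E-1}$, the $\mu(e_\alpha)$ are chain maps and
\[
\mu(1)\simeq\mathrm{id},\qquad \mu(e_\alpha)\mu(e_\beta)\simeq\mu(e_\alpha*e_\beta),\qquad\Delta\simeq\sigma\Delta,
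\]
through chain homotopies of valuation at least $-1$.
\end{prop}

\begin{proof}
We take the perturbations small enough that the curvature bounds of Section \ref{sec:marked} hold throughout the following cobordisms. Lemma \ref{lem:compact} shows that $\mu(e_\alpha)$ is a chain map. It also shows that changing the data, or changing a pseudocycle by a bordism, changes a count by a chain homotopy.

For the label $1$ there is no constraint, so we may use the translation invariant data that define $d$. The only rigid solutions are then the constant ones without free points. This gives the first relation.

For the second relation, use two fixed points $(\pm r,0)$ with $r\in[0,\infty]$. The end $r=\infty$ gives the composition. At $r=0$ the domain is a cylinder with a sphere attached, and the sphere carries both fixed points. Matching at the node is a constraint in the diagonal. We replace it by $\sum e_\alpha\otimes e^\alpha$, using a bordism of pseudocycles between multiples of order prime to $p$. We then deform the data to product data. This can be done separately for each distribution of the free points, because they avoid the node in dimensions at most one. The spheres contribute the structure constants of Proposition \ref{prop:reduce}, so the count is $\mu(e_\alpha*e_\beta)$.

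For the third relation, take two copies of $\Sigma_k$. Cut both along the arc $\{0\}\times[0,\vartheta]$, where $0<\vartheta<k$, and reglue them crosswise. The result is a double cover of $\Sigma_k$ branched at two points, with two inputs and two outputs. As $\vartheta\to0$ it degenerates to the two original cylinders, joined at a node over $(0,0)$. As $\vartheta\to k$ it again degenerates to two cylinders joined at a node over $(0,0)$, but now each input is connected to the other output. Treat both nodes as above. The two ends of the family give $\Delta$ and $\sigma\Delta$, where the Koszul sign comes from reordering the orientation lines of the outputs.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
By Lemma \ref{lem:bars}, the reduction of $\CF_k$ modulo $T^C$ is a sum of bars of length less than $C$ and a summand with zero differential. Bars have Euler characteristic zero, so that summand has Euler characteristic $\chi(M)=B$. It suffices to show that it has no odd generator, for then its rank is $B$.

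Suppose it has one. Then there are an odd element $w\in\CF_k$ and a $\Lambda^0_{\F_p}$-valued functional $v$ with
\[
dw\equiv0,\qquad vd\equiv0\pmod{T^C},\qquad v(w)=1.
\]
Define a quantum cohomology class $g$ by $\langle g,a\rangle=v(\mu(a)w)$. Then $\nu(g)\geq-1$, and the first relation of Proposition \ref{prop:relations} gives
\begin{equation}\label{eq:one}
\langle g,1\rangle\equiv1\pmod{T^{C-1}}.
\end{equation}

Let $a$ be a basis class and put $w'=\mu(a)w$. This element is odd, has valuation at least $-1$, and is closed modulo $T^{C-1}$. Apply the third relation to $w\otimes w'$, and evaluate the functional $y\otimes y'\mapsto v(y)v(y')$. The homotopy contributes a multiple of $T^{C-2}$. Since $\Delta(w\otimes w')$ is a sum of products of odd elements, $\sigma$ changes the sign of its value. As $p$ is odd, we obtain
\[
\sum_\alpha v(\mu(e_\alpha)w)\;v(\mu(e^\alpha)\mu(a)w)\equiv0\pmod{T^{C-2}}.
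\]
By the second relation, the left side is congruent to
\[
\sum_\alpha\langle g,e_\alpha\rangle\langle g,e^\alpha*a\rangle=\langle g*g,a\rangle.
\]
Hence $g*g\equiv0$ modulo $T^{C-2}$.

It follows that $(\mathsf M_g\mathsf M_{e_\beta})^2\equiv0$ modulo $T^{C-2}$ for every $\beta$. The eigenvalues of $\mathsf M_g\mathsf M_{e_\beta}$, and hence its trace, have valuation at least $C/2-1$. These traces are obtained by applying the matrix $(\Tr(\mathsf M_{e_\alpha}\mathsf M_{e_\beta}))$ to the coordinates of $g$. That matrix is integral and its determinant has valuation $C_0$. Cramer's rule gives
\[
\nu(g)\geq C/2-1-C_0=1,
\]
contradicting \eqref{eq:one}.\qed

\section{The $\Z/p$-equivariant complex}\label{sec:equiv}
Let $H$ generate $\phi$, with $\Fix(\phi)$ finite. With $\eps_1$ as in (L1), put
\[
\eps=\min\{\eps_1,\kappa/2\},\qquad E=p\eps/2,\qquad N_p=N(\phi,\F_p).
\]
Note that $\eps$ does not depend on $p$. We take $p$ good, admissible and so large that $E\geq2C$ and $E\geq2\eps$. We also assume that $\Fix(\phi^p)$ is finite. The group $G=\Z/p$ acts on $\Sigma_p$, with generator $\tau(s,t)=(s,t+1)$.

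\subsection{Equivariant transversality}

\begin{prop}\label{prop:trans}
There are $J$ near $J_0$ and $1$-periodic Hamiltonians $F$ arbitrarily close to $H$ such that $(F,J)$ is both $(1,E+1)$-regular and $(p,E+1)$-regular. Every $\tau$-invariant $p$-trajectory of energy at most $E+1$ covers a local $1$-trajectory.
\end{prop}

\begin{proof}
Fix $J$ satisfying (R1), close enough to $J_0$ for (L1) to apply with $k=1$ and $k=p$. A generic $F$ has non-degenerate $1$-orbits and $p$-orbits. Spheres with $c_1\leq1$ sweep out a set of codimension at least two, so conjugating $F$ by a small Hamiltonian diffeomorphism achieves (R2). From now on we add to $F$ only small $1$-periodic functions vanishing to second order along these orbits. A generic such perturbation gives (R3) for $k=1$, by \cite[Theorem 5.1]{FHS} and \cite[Section 3]{HS}. It remains to prove (R3) for $k=p$.

\textbf{Case 1: $u$ is $\tau$-invariant.} Then $u$ covers a $1$-trajectory $\underline u$ of energy at most $(E+1)/p<\eps$. So $\underline u$ is local, near some $x\in\Fix(\phi)$. In a $1$-periodic unitary trivialization the linearized operator is
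\[
L_u=\partial_s+i\partial_t+S(s,t).
\]
By (L1), $S$ is uniformly close to the matrix $S_x(t)$ determined by $H$ along $x$. The operator commutes with $\tau$, and on invariant sections it is $L_{\underline u}$.

The kernel of the self-adjoint operator $i\partial_t+S_x$ on $\R/p\Z$ is $\ker(d\phi_x^p-1)$. By admissibility it consists of invariant sections. Thus $\partial_s+i\partial_t+S_x$ is invertible on the complement of the invariant sections, and so is $L_u$ when $F$ is close to $H$. Therefore $u$ has the same index, cokernel and image as $\underline u$, and it inherits (R3).

\textbf{Case 2: $u$ is not $\tau$-invariant.} We may assume that $u$ is non-constant, since constant trajectories are covered by (R2). For $j\neq0$ in $G$, the trajectory $u_j=u\circ\tau^j$ is not an $s$-translate of $u$. Indeed, a non-zero translation would make $u$ periodic in $s$, and the zero translation would make $u$ invariant because $p$ is prime.

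Call $(s,t)$ \emph{injective} if $\partial_su(s,t)\neq0$, the point $(t\bmod1,u(s,t))$ lies on no $p$-orbit, and
\[
u(s,t)\neq u_j(s',t)\quad\text{for all }(s',j)\neq(s,0).
\]
We claim that injective points form an open dense set. For the condition with $j=0$, and for openness, this is the argument of \cite[Theorem 4.3]{FHS}. Suppose that for some $j\neq0$ we had $u(s,t)\in u_j(\R,t)$ on an open set. The zeros of $\partial_su_j$ are discrete. By Baire's theorem we would then have $u(s,t)=u_j(f(s,t),t)$ on a smaller open set, with $f$ smooth and $\partial_su_j\neq0$. Floer's equation gives
\[
(\partial_sf-1)\,\partial_su_j+\partial_tf\,J\partial_su_j=0,
\]
so $f=s+\mathrm{const}$. By unique continuation $u_j$ would be a translate of $u$. This proves the claim.

Near an injective point, a $1$-periodic perturbation of $F$ affects only one sheet of $u$. So the usual argument applies, as follows. Let $\xi$ be the section component of a functional annihilating the image of the universal linearized operator together with evaluation at a point $z_0$. Then $L_u^*\xi$ is supported at $z_0$. Varying $F$ near injective points shows that $\xi=h\,\partial_su$ with $h$ real and $\partial_sh=0$, as in the proof of \cite[Theorem 5.1]{FHS}. On a half-cylinder not containing $z_0$, the integral $\int\langle\xi,\partial_su\rangle\,dt$ is independent of $s$ and decays, so it is zero. Hence $h$ vanishes for some $t$. Then $\xi$ vanishes on a ray, so $\xi=0$ by unique continuation, and the whole functional is zero.

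Thus the universal space of such trajectories is regular and its evaluation map is a submersion. Spheres with $c_1=0$ sweep out a set of codimension four, so the Sard--Smale theorem gives (R3).
\end{proof}

Fix such a pair $(F,J)$, with $F$ so close to $H$ that (L3) holds and $|\eta|\leq\delta$ on all $1$-orbits and $p$-orbits, where
\[
2\delta<\min\{1,\eps,\eps_p\}.
\]
For $m\geq1$ the group $G$ acts freely on the space $\Sigma_p^m/\R$ of free points. We may therefore choose the generic data defining $\CF_p$ to be $G$-invariant. Then $\tau$ acts on $\CF_p$ and commutes with $d$. As $p$ is odd, $\tau$ acts trivially on the orientation line of an invariant orbit. So we can orient the generators in such a way that $\tau$ permutes them.

\subsection{The Tate complex}
For a complex $(V,d)$ with an action of $G$, consider on $V\oplus V$ the differential
\[
D_q=\begin{pmatrix}d&q(1+\tau+\dots+\tau^{p-1})\\1-\tau&-d\end{pmatrix},
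\]
where $q$ is a formal variable and the second summand has shifted parity. Let $Y^+(V)$ be the resulting complex of power series in $q$. It computes the group cohomology of $G$ with coefficients in $V$. For $V$ of finite rank, let $Y(V)$ be the \emph{Tate complex} given by the same matrix over the ground field $\cK=\F_p((q))$. We use two elementary facts.
\begin{enumerate}
\item[(T1)] If $V$ is the direct sum of $p$ subcomplexes permuted cyclically by $\tau$, then $Y(V)$ is contractible.
\item[(T2)] If $V$ is contractible after forgetting the action, then $Y^+(V)$ is contractible.
\end{enumerate}
For (T1), note that $Y(V)$ is a tensor product with the acyclic complex $Y(\F_p[G])$. For (T2), a contraction of $V$ gives a map $h$ with $D_qh+hD_q$ equal to the identity plus a $q$-adically nilpotent term.

\subsection{The equivariant pair-of-pants product}
The next statement is a truncated, deformed version of the product isomorphism of \cite{Se2,SZ,Sh}; compare \cite[Section 5]{AL}. We follow the proof given in those papers. Let $G$ act on $\CF_1^{\otimes p}$ by cyclic permutation, with Koszul signs.

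\begin{prop}\label{prop:pants}
Modulo $T^E$, the complexes $Y(\CF_1^{\otimes p})$ and $Y(\CF_p)$ are homotopy equivalent over $\Lambda^0_\cK$.
\end{prop}

\begin{proof}
Let $\Pi$ be the $p$-fold cyclic cover of $\Sigma_1$ branched at $(0,0)$, with $p$ input ends of degree one and one output end of degree $p$. Give $S^\infty$ its standard free $G$-cell structure, with cellular chain complex $\cW$ over $\F_p$. Regard $\Pi$ as a family of domains parametrized by $S^\infty$. Since $G$ acts freely on the parameters, we can choose generic $G$-invariant data cell by cell, consistent with the data of $\CF_1$ and $\CF_p$. For $m=0$ we take the perturbations uniformly small, with support in a fixed compact set. For $m\geq1$ we take them small enough that all weights are positive. Counting solutions whose parameter lies in a given cell defines a $G$-equivariant map
\[
P:\cW\otimes\CF_1^{\otimes p}\longrightarrow\CF_p.
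\]

We first find its lowest terms, which have $m=0$. The unperturbed equation is flat, so its solutions have $e(u)\geq0$. Equality holds only for the constant solutions, which have all inputs equal to one orbit $x$ and output its iterate $x^{(p)}$. By compactness there is a gap above zero. Hence, for small perturbations, all weights are non-negative, and the solutions of weight zero are close to the constant ones. In particular, Lemma \ref{lem:compact} shows that $P$ is a chain map modulo $T^E$.

The linearized operator at a constant solution is injective, by the energy identity for the linearized flat equation. Its cokernel $O_x$ is a representation of $G$. The invariant part of $O_x$ is the cokernel of the operator for the constant $1$-trajectory at $x$, which is zero. So $O_x$ is a sum of non-trivial rotation representations. Its Euler class in $H^*(G;\F_p)$ is therefore a non-zero multiple of a power of $q$. Solutions near the constant one are the zeros of an equivariant map $S^\infty\to O_x$. Thus the weight zero part of $P$ sends $x^{\otimes p}$ to $x^{(p)}$ through a cellular cocycle representing this Euler class, up to sign, and it vanishes on the other generators.

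By (T2), the augmentation $\cW\to\F_p$ induces a homotopy equivalence from $Y^+(\cW\otimes\CF_1^{\otimes p})$ to $Y^+(\CF_1^{\otimes p})$. Composing an inverse with $Y^+(P)$ gives a chain map $Y^+(\CF_1^{\otimes p})\to Y^+(\CF_p)$. By Gromov compactness, only finitely many weights below $E$ occur. So the entries of this map lie in $\Lambda^0_\cK/T^E$, and we obtain a chain map of Tate complexes.

Modulo the maximal ideal, the differentials of $\CF_1$ and $\CF_p$ vanish. By (T1), only the generators $x^{\otimes p}$ and $x^{(p)}$ then contribute to Tate cohomology. On these the map is multiplication by an Euler class, which is invertible. Its cone is therefore contractible modulo the maximal ideal. Lifting a contraction $h$ makes $Dh+hD$ invertible, where $D$ is the differential of the cone. So the cone is contractible.
\end{proof}

\begin{prop}\label{prop:tate}
The differential of $Y(\CF_p)$ satisfies $\lambda_j(D_q)\geq E/2$ for all $j>n_p-N_p$.
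\end{prop}

\begin{proof}
By (L1) and $\eps\leq\kappa/2$, the differential of $\CF_1$ agrees modulo $T^\eps$ with the contribution of local trajectories without marked points. That contribution is conjugate to the local differential over $\F_p$ by the diagonal matrix with entries $T^{\eta(y)}$. By \eqref{eq:PAQ} it has exactly $(n_1-N_p)/2$ finite elementary divisors, all at most $2\delta<\eps$.

Use Lemma \ref{lem:bars} to write $\CF_1=\bigoplus V_i$ modulo $T^{E/2}$, where each $V_i$ is a bar or has rank one. The summands other than the bars of length less than $\eps$ have total rank $N_p$. By (T1), $Y(\CF_1^{\otimes p})$ is homotopy equivalent to $\bigoplus Y(V_i^{\otimes p})$. A summand of rank one gives two generators with zero differential.

For a bar $dy=T^\beta z$, grade $V_i^{\otimes p}$ by the number of factors $z$. In degrees $1,\dots,p-1$ the action of $G$ is free, so these degrees can be cancelled in the Tate complex. Two copies of $y^{\otimes p}$ and two copies of $z^{\otimes p}$ remain. Each step in the grading costs a factor $T^\beta$, so the remaining differential maps the first pair to the second and is divisible by $T^{p\beta}$. The result is a sum of two bars, or has smaller rank of differential, and its differential vanishes modulo $T^{E/2}$ if $\beta\geq\eps$.

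Over a local ring, homotopy equivalent finite free complexes are isomorphic up to adding bars of length zero. By Proposition \ref{prop:pants}, the complex $Y(\CF_p)$ is therefore, modulo $T^{E/2}$, a sum of bars and a complex with zero differential of rank at least $2N_p$. Its total rank is $2n_p$, so there are at most $n_p-N_p$ bars.
\end{proof}

\section{Proof of Theorem \ref{main}}
We keep the notation of Section \ref{sec:equiv}, with $p$ large. By hypothesis,
\[
N_p\geq N(\phi,\Q)>B.
\]
By admissibility, every point of $\Fix(\phi^p)\setminus\Fix(\phi)$ is simple. If $\Fix(\phi^p)$ is infinite there is nothing to prove, so we assume it is finite.

\subsection*{Proof of (i)}
Suppose that $\Fix(\phi^p)=\Fix(\phi)$. By (L3), $\tau$ fixes every generator of $\CF_p$. Hence $G$ permutes the solutions counted in each entry of $d$, preserving their signs and weights.

The action is free on solutions with marked points. By Proposition \ref{prop:trans}, it is also free on non-local trajectories without marked points. These contributions therefore vanish in $\F_p$, and $d$ is diagonally conjugate to the sum of the local differentials. By (L2), it has rank $(n_p-N_p)/2$. On the other hand, Theorem \ref{thm:upper} shows that its rank is at least $(n_p-B)/2$. Thus $N_p\leq B$, a contradiction.

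\subsection*{Proof of (ii)}
Write $r=r_p(\phi)$. We compare the matrix $D_q$ of $Y(\CF_p)$ with its specialization $D_0$ at $q=0$, which is the differential of the cone of $1-\tau$.

By Theorem \ref{thm:upper}, after row and column operations $d$ has a square submatrix $A$ of size $(n_p-B)/2$ with $\nu(A^{-1})\geq-C$. After the same operations, $D_0$ has a submatrix
\[
\begin{pmatrix}A&0\\ A'&-A\end{pmatrix},\qquad\nu(A')\geq0,
\]
whose inverse has valuation at least $-2C$. Hence
\begin{equation}\label{eq:2C}
\lambda_j(D_0)\leq2C\quad\text{for }j\leq n_p-B.
\end{equation}

Rescale each generator $y$ by $T^{\pm\eta(y)}$, with the sign that gives weight zero to local trajectories without marked points. This rescaling commutes with $\tau$. Since $2\delta<\min\{\eps_p,\kappa/2\}$, all other terms of $d$ keep positive weight. Denote the rescaled matrices by $D'_q$ and $D'_0$. They have non-negative valuation. By \eqref{eq:PAQ}, the rescaling changes each elementary divisor by at most $2\delta<1$.

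Modulo the maximal ideal, $D'_0$ is the cone of $1-\tau$ on the sum of the local complexes at the points of $\Fix(\phi^p)$. For $x\in\Fix(\phi)$, this cone has homology of dimension $2\dim\HFl(\phi,x;\F_p)$, by (L2) and (L3). For a simple orbit through $x$, the $p$ local complexes are permuted cyclically. The kernel and cokernel of $1-\tau$ on $\F_p[G]$ are one-dimensional, so the whole orbit contributes $2\dim\HFl(\phi^p,x;\F_p)$. The total homology therefore has dimension $2(N_p+r)$. It follows that exactly $n_p-N_p-r$ elementary divisors of $D'_0$ are zero. With \eqref{eq:2C} this gives
\[
\sum_{j\leq n_p-B}\lambda_j(D'_0)\leq(N_p+r-B)(2C+1).
\]
Proposition \ref{prop:tate} gives
\[
\sum_{j\leq n_p-B}\lambda_j(D'_q)\geq(N_p-B)(E/2-1).
\]
Each of these sums is the least valuation of a minor of size $n_p-B$. The minors of $D'_q$ are polynomials in $q$, and setting $q=0$ cannot decrease their valuations. So the second sum is at most the first. Recalling that $E=p\eps/2$, we obtain
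\[
r\geq(N_p-B)\left(\frac{p\eps/4-1}{2C+1}-1\right).
\]
Since $C\geq4$, for all large $p$ this yields
\[
r_p(\phi)\geq\frac{\eps}{10C}\,\big(N(\phi,\Q)-B\big)\,p.
\]
Neither $\eps$ nor $C$ depends on $p$, which completes the proof.\qed

\end{document}
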